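# Finding exact local maxima of the spiked tensor model and of other random landscapes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the problem of computing an exact local maximum of a non-convex function that depends on noisy data. The guiding example is the likelihood of the spiked tensor model of order $k$ in dimension $n$. It has exponentially many local maxima, and the most numerous ones are nearly degenerate. Known algorithms find approximately critical points, which need not be close to any true maximum.

We prove that gradient ascent reaches a non-degenerate local maximum in polynomial time, provided the data perform a slow random walk that ends at their observed value. Apart from smoothness, the only requirement on the function is a transversality condition. The same mechanism shows that every combinatorial local search problem with a linear objective has polynomial smoothed complexity. Examples include local max-cut on arbitrary graphs and pure equilibria of congestion games.

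In the spiked tensor model with signal-to-noise ratio $\lambda\ll n^{(k-6)/2}$, we show that such an ascent is captured after $O(n^4)$ steps by a local maximum that is uncorrelated with the signal. For $k\ge 11$, this range includes values of $\lambda$ at which spectral methods succeed.

## 1. Introduction

Many estimators in high-dimensional statistics are computed by local ascent on a non-convex objective. It is customary to study the local maxima of the objective, on the understanding that the algorithm will end at one of them. This is justified when all critical points are well conditioned [MBM18]. It is much less clear for rough landscapes.

The simplest rough example is the spiked tensor model [RM14]. One observes
$$Y=\lambda\,u^{\otimes k}+\frac{1}{\sqrt{2n}}\,G ,$$
where $k\ge3$, $u\in\mathbb S^{n-1}$ is unknown, and $G\in(\mathbb R^n)^{\otimes k}$ has i.i.d. standard normal entries. Maximum likelihood estimation requires maximizing
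$$f(x)=\langle Y,x^{\otimes k}\rangle,\qquad x\in\mathbb S^{n-1}. \tag{1}$$
Symmetrizing $G$ does not change $f$. The global maximum is informative once $\lambda$ exceeds a constant, but known efficient algorithms need $\lambda\gtrsim n^{(k-2)/4}$ [RM14, HSS15].

Ben Arous, Mei, Montanari and Nica [BMMN19] showed that the expected number of local maxima of $f$ near the equator $\langle u,x\rangle=0$ is exponential in $n$. They argued heuristically that these maxima capture randomly initialized ascent algorithms unless $\lambda\gtrsim n^{(k-2)/2}$, and asked for a rigorous connection.

A basic step in this picture has been missing. To our knowledge, no polynomial-time algorithm has been shown to reach any of the equatorial maxima, even for $\lambda=0$. The formulas of [BMMN19] indicate the difficulty. On the equator, the count is dominated by maxima of height $\sqrt{2(k-1)/k}$, where the spectrum of the Hessian touches zero.

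Standard methods find a point with gradient at most $\varepsilon$ in time $\mathrm{poly}(1/\varepsilon)$. To conclude that a true maximum is nearby, one needs curvature of order at least $\sqrt\varepsilon$. A union bound over exponentially many critical points guarantees only an exponentially small curvature. Thus nothing has ruled out that every algorithm creeps along nearly flat valleys for an exponential time.

In this paper we show that a small change to gradient ascent removes this obstruction, and that it does so in great generality. We let the data follow a slow random walk of random length that terminates at the observed data. One gradient step is taken for each step of the walk. Our results can be summarized as follows.

1. For any smooth objective whose gradient responds to the noise in every direction, the algorithm finds a well-conditioned local maximum in polynomial time. No assumption is made on the number or the conditioning of the critical points.
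2. A discrete version finds an exact local optimum of any local search problem with randomly perturbed linear weights, again in polynomial time. Many such problems are PLS-complete in the worst case.
3. For the likelihood (1) with $\lambda\ll n^{(k-6)/2}$, the iterates converge to a local maximum whose correlation with $u$ is $O(n^{-1/2})$.

Let us emphasize what is not proved. The third result falls short of the conjectured exponent $(k-2)/2$ by $2$, and it covers constant $\lambda$ only when $k\ge7$. Also, none of the results concerns ascent on a fixed objective, without the walk.

Section 2 states the results and the ideas of the proofs. Section 3 discusses earlier work, and Section 4 contains the proofs.

## 2. Main results

We write $|\cdot|$ for the Euclidean norm. Running times count gradient evaluations or neighborhood searches, in real arithmetic.

A random vector $w\in\mathbb R^D$ is called *$\sigma$-diffuse* if
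$$d_{\rm TV}(w,\,w+a)\le |a|/\sigma\qquad\text{for all }a\in\mathbb R^D .$$
The main example is $w\sim\mathsf N(\bar w,\sigma^2I)$ with $\bar w$ arbitrary and unknown. This is the model of smoothed analysis [ST04]. Independent coordinates that are uniform on intervals of length $\sigma\sqrt D$ also qualify.

Given $w$ and parameters $J\in\mathbb N$, $\tau>0$, the *backward walk* is defined as follows. Independently of $w$ and of each other, draw $K$ uniformly from $\{0,\dots,J-1\}$ and $\xi_1,\xi_2,\ldots\sim\mathsf N(0,I_D)$. Set
$$w_j=w-\sqrt\tau\sum_{i=j+1}^K\xi_i\quad(0\le j<K),\qquad w_j=w\quad (j\ge K). \tag{2}$$

### 2.1 Smooth landscapes

Let $F(x,w)$ be a $C^3$ objective, with $x\in\mathcal X$ and $w$ in a closed convex set $\mathcal W\subseteq\mathbb R^D$. We treat two kinds of domain together.

* **Sphere.** Here $\mathcal X=\mathbb S^{n-1}$ and $\Pi(x)=x/|x|$. Functions are extended to $\Omega=\{|x|\ge1/2\}$ by $F(x,w)=F(\Pi(x),w)$, so that $\nabla_xF$ is the Riemannian gradient on $\mathcal X$. We denote the Riemannian Hessian by $\mathrm{Hess}\,F$.
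* **Euclidean.** Here $\mathcal X=\Omega\subseteq\mathbb R^n$ is closed and convex, $\Pi(x)=x$, all vectors are tangent, and $\mathrm{Hess}\,F=\nabla_x^2F$. The set $\mathcal X$ only serves to confine the iterates: we assume that $x+\nabla_xF(x,w)\in\mathcal X$ on $\mathcal X\times\mathcal W$.

We make two assumptions.

**(A1) Smoothness.** On $\Omega\times\mathcal W$, the function $F$ and its first three derivatives in $(x,w)$ have operator norm at most $1$.

**(A2) Transversality.** There is $\alpha\in(0,1]$ such that, for all $(x,w)\in\mathcal X\times\mathcal W$ and all unit vectors $v$ tangent at $x$,
$$\big|\nabla_w\langle v,\nabla_xF(x,w)\rangle\big|\ge\alpha .$$

The first assumption is a normalization, arranged by multiplying the objective by a step size. The second is a quantitative form of the usual hypothesis under which Sard's theorem makes $F(\cdot,w)$ a Morse function for almost every $w$.

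The algorithm is
$$x_{j+1}=\Pi\big(x_j+\nabla_xF(x_j,w_j)\big), \tag{3}$$
with the convention that $x_{j+1}=x_j$ if $w_j\notin\mathcal W$. From time $K$ on, this is ordinary gradient ascent on $F(\cdot,w)$.

**Theorem 1.** *Assume (A1) and (A2), and let $\sigma\in(0,1]$, $\delta\in(0,1/2]$. Let $w$ be $\sigma$-diffuse, and suppose that the ball of radius $\sigma$ around $w$ lies in $\mathcal W$ with probability at least $1-\delta$. Set*
$$\ell=\Big\lceil\frac{20\,D}{\delta^5\alpha^2\sigma^2}\Big\rceil,\qquad J=\Big\lceil\frac{12000\,\ell^4}{\delta}\Big\rceil,\qquad \tau=\frac{\delta^2\sigma^2}{DJ}.$$
*Run (3) along the walk (2) from any fixed $x_0\in\mathcal X$. Then, with probability at least $1-11\delta$, there is a point $x_\star$ such that*
$$\nabla_xF(x_\star,w)=0,\qquad \mathrm{Hess}\,F(x_\star,w)\preceq-\frac{1}{2\ell}I,\qquad |x_{J+t}-x_\star|\le e^{-t/(4\ell)}\quad\text{for all }t\ge0 .$$

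An exact local maximum is therefore located to accuracy $\varepsilon$ in $\mathrm{poly}(D,1/\alpha,1/\sigma,1/\delta)\cdot\log(2/\varepsilon)$ steps.

Assumption (A2) is mild. For a linear perturbation $F(x,w)=h\,[f_0(x)+\langle w,x\rangle]$ of an arbitrary function $f_0$, it holds with $\alpha=h$.

The dependence on the data may also be nonlinear. Consider an empirical risk $F(x,w)=-\frac hN\sum_{i\le N}L_i(\langle w^{(i)},x\rangle)$ on the sphere, with covariates $w=(w^{(1)},\dots,w^{(N)})$. Since $v\perp x$, the left side of (A2) is at least
$$\frac hN\Big(\sum_{i\le N}L_i'(\langle w^{(i)},x\rangle)^2\Big)^{1/2}.$$
So it suffices that the residuals cannot all be tiny at the same time.

### 2.2 The spiked tensor model

Theorem 1 applies to the likelihood (1) at every signal-to-noise ratio.

**Corollary 1.** *Fix $k\ge3$. For every $\lambda\ge0$ and $\delta,\varepsilon\in(0,1/2]$, with probability at least $1-11\delta$, a point within distance $\varepsilon$ of a non-degenerate local maximum of $f$ can be computed from $Y$ in $\mathrm{poly}(n,1+\lambda,1/\delta)\cdot\log(1/\varepsilon)$ steps.*

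If weak recovery is computationally hard for $\lambda\ll n^{(k-2)/4}$, as conjectured, the maximum found in that regime must be uninformative. To obtain an unconditional statement, we use a walk that preserves the noise level.

Let $K$ be uniform on $\{0,\dots,J-1\}$, let $G_1,G_2,\dots$ be independent copies of $G$, and put $\rho=1-1/J$. Define $Y_j=Y$ for $j\ge K$, and
$$Y_{j-1}=\rho\,Y_j+\sqrt{\frac{1-\rho^2}{2n}}\;G_j\qquad(1\le j\le K). \tag{4}$$
Given $K$, each $Y_j$ is again a spiked tensor with spike $u$, and its signal-to-noise ratio lies between $\lambda/4$ and $\lambda$. Starting from a uniformly random $x_0$, run
$$x_{j+1}=\Pi\big(x_j+h\,\mathrm{grad}\,f_j(x_j)\big),\qquad f_j(x)=\langle Y_j,x^{\otimes k}\rangle . \tag{5}$$

**Theorem 2.** *Fix $k\ge3$ and $\delta\in(0,1/2]$. There are constants $h=h(k)>0$ and $C=C(k,\delta)$ such that the following holds with $J=\lceil Cn^4\rceil$. Suppose that $\lambda\,n^{-(k-6)/2}\to0$. Then for large $n$, with probability at least $1-10\delta$, the iteration (5) converges to a local maximum $x_\star$ of $f$, and*
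$$|\langle u,x_\star\rangle|\le\frac{C}{\sqrt n},\qquad \mathrm{Hess}\,f(x_\star)\preceq-\frac1{Cn}I,\qquad |x_{J+t}-x_\star|\le e^{-t/(Cn)}\quad\text{for all }t\ge0 .$$

For $\lambda=0$, this computes an exact local maximum of the spherical $k$-spin Hamiltonian, for every $k\ge3$. For $k\ge7$, the theorem covers every constant $\lambda$, which is the regime of [BMMN19]. For $k\ge11$ we have $(k-6)/2>(k-2)/4$. The uninformative maxima then trap this algorithm forever, even on instances that spectral methods solve in polynomial time.

### 2.3 Discrete landscapes

A *linear local search problem* consists of a finite set $\mathcal S$, a neighborhood $\mathcal N(s)\subseteq\mathcal S$ for each $s\in\mathcal S$, and a map $\phi:\mathcal S\to\mathbb Z^D$ with $|\phi(s)|\le R$. Given weights $w\in\mathbb R^D$, the value of $s$ is $\langle w,\phi(s)\rangle$. A local optimum is a state with no neighbor of strictly larger value.

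The algorithm starts from any fixed $s_0$. At time $j$ it evaluates the neighbors of $s_j$ with the weights $w_j$. If some neighbor improves the value by more than $\sqrt\tau$, then $s_{j+1}$ is the first such neighbor. Otherwise $s_{j+1}=s_j$.

**Theorem 3.** *Let $w$ be $\sigma$-diffuse, let $\delta\in(0,1/2]$, and choose*
$$J\ge\frac{256\,R^2D}{\delta^4}\Big(1+\frac{\mathbb E|w|}{\sigma}\Big)^2,\qquad \tau=\frac{\delta^2\sigma^2}{DJ}.$$
*Run the algorithm along the walk (2). Then $s_K$ is an exact local optimum for the weights $w$, with probability at least $1-2\delta$.*

Local optimality can be checked, so one may repeat the procedure with $\delta=1/2,1/4,\dots$ until it succeeds. Suppose that $R$ and $\mathbb E|w|$ are polynomially bounded and that neighborhoods can be searched in polynomial time. The resulting algorithm never errs, and with probability $1-\delta$ it stops in time polynomial in the instance size, $1/\sigma$ and $1/\delta$. This is the tail-bound notion of polynomial smoothed complexity used in [BV06].

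The following problems are covered, each with $\phi\in\{0,1\}^D$:

* local max-cut on an arbitrary graph, where only the existing edges are perturbed;
* $r$-opt tours for the traveling salesman problem with perturbed edge lengths, for any fixed $r$;
* pure Nash equilibria of congestion games with explicitly listed strategies and perturbed cost tables, through Rosenthal's potential [Ros73].

### 2.4 Proof ideas

Suppose first that the data perform a *forward* random walk. Each increment is independent of the current iterate, so to first order it does not change the objective on average. The gains of all the gradient steps therefore add up to $O(1)$. At a typical time, the squared gradient is $O(1/J)$.

Now suppose that the Hessian has an eigenvalue $-\gamma$ close to zero. The corresponding component of the gradient receives noise of variance at least $\alpha^2\tau$ at each step, and relaxes only on the time scale $1/\gamma$. Its square thus grows to about $\alpha^2\tau/\gamma$. Comparing the two estimates gives $\gamma\gtrsim\alpha^2J\tau$. In other words, a nearly flat point absorbs energy from the walk faster than the total budget allows.

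This lower bound on the curvature involves only the total variance $J\tau$. The gradient, in contrast, tends to zero as $J$ grows with $J\tau$ fixed. At most times the gradient is therefore much smaller than the square of the curvature, and this certifies a true maximum nearby.

It remains to make the observed data occur at a typical time. This is the role of the random length $K$. Since the walk moves much less than the noise, a backward walk that ends at $w$ is statistically close to a forward walk stopped at time $K$.

## 3. Related literature

The expected number of critical points of $f$ was computed in [ABČ13] for $\lambda=0$, and in [BMMN19] for fixed $\lambda$. A second moment analysis for $\lambda=0$ appears in [Sub17], and typical counts for $\lambda>0$ were predicted in [RBBC19].

Ben Arous, Gheissari and Jagannath [BGJ20] proved that gradient flow and Langevin dynamics recover the spike above the exponent $(k-2)/2$. Below it, they proved that Langevin dynamics fails from a Gibbs initialization. Power iteration is analyzed in [WZ24]. Das and Schramm [DS26] showed that annealing combined with time averaging reaches the exponent $(k-2)/4$. None of these works proves convergence to an uninformative maximum.

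For $\lambda=0$, Subag [Sub21] reaches the threshold energy by Hessian ascent. He points out that bounding the time needed by gradient flow to reach a local optimum is difficult, because of shallow regions. Sellke [Sel23] proved that low temperature Langevin dynamics reaches the threshold energy, using approximate local maxima. Huang and Sellke [HS25] proved that it does not find wells of constant curvature in bounded time. This is consistent with the vanishing curvature bound in Theorem 2.

In non-convex optimization, randomly initialized gradient ascent avoids strict saddles [LSJR16], but it may need exponential time to do so [DJL+17]. Perturbed gradient methods find approximate second-order critical points in time $\mathrm{poly}(1/\varepsilon)$ [GHJY15, JNG+21]. These give true maxima under a quantitative strict saddle assumption, which Theorem 1 does not need. We borrow from [JNG+21] the observation that iterates which gain little cannot move far.

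In the worst case, a polynomial dependence on $1/\varepsilon$ is unavoidable in the oracle model [CDHS20]. With constraints, finding high-precision stationary points is complete for $\mathrm{PPAD}\cap\mathrm{PLS}$ [FGHS23]. Theorem 1 does not treat active constraints.

Local max-cut and congestion games are PLS-complete [JPY88, SY91, FPT04], although approximate local optima are easy to find [OPS04]. The smoothed analyses known to us concern the standard improvement algorithm. For max-cut they give quasi-polynomial bounds on general graphs [ER17, CGV+20], and polynomial bounds on complete graphs [ABPW17]. For congestion games they treat restricted classes [GGM24] or approximate equilibria [Gia24]. Those results allow arbitrary bounded densities. Theorem 3 requires diffuse noise and uses a different algorithm, but it needs no structure in the problem.

The algorithm has several ancestors. Following a solution along a random path of instances is the basis of homotopy methods for complex polynomial systems [BP11, BC11]. These rely on the fact that singular instances have real codimension two, whereas a path of real instances does meet points where a local maximum disappears. Perturbing the data with vanishing noise is an old heuristic for local search [CH93]. Our bound on the total gain is related to the analysis of perturbed leaders in online learning [KV05, DLN13], where a global optimization oracle is available. Finally, the change of measure in Lemma 4 is a standard tool for query lower bounds, see e.g. [SER18].

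## 4. Proofs

### 4.1 Definitions and notations

Let $F$ be a function of $x$ alone, and let $\gamma\in(0,1]$. We say that $x\in\mathcal X$ is *$\gamma$-certified* for $F$ if
$$|\nabla F(x)|\le\gamma^2/24\qquad\text{and}\qquad \mathrm{Hess}\,F(x)\preceq-\gamma I .$$

The injective norm $\|T\|_{\rm inj}$ of a tensor is the maximum of $\langle T,y_1\otimes\dots\otimes y_k\rangle$ over unit vectors $y_i$. A standard net argument [TS14] gives a constant $c_k\geq 1$ such that
$$\mathbb P\big(\|G\|_{\rm inj}>c_k\sqrt n\big)\le e^{-n},\qquad \mathbb E\|G\|_{\rm inj}^2\le c_k^2\,n. \tag{6}$$
Moreover, on $\{|x|\ge1/2\}$, the function $\langle T,\Pi(x)^{\otimes k}\rangle$ and its first three derivatives are bounded by $\|T\|_{\rm inj}$ times a constant depending only on $k$.

### 4.2 Preliminary lemmas

The first two lemmas are deterministic.

**Lemma 1.** *Let $x\in\mathcal X$, $g=\nabla F(x)$ and $x^+=\Pi(x+g)$.*

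*(a) We have $|x^+-x|\le|g|$ and $|x^+-x-g|\le|g|^2/2$.*

*(b) For tangent $v$, the vector $\mathrm{Hess}\,F(x)v$ is the tangential part of $\nabla^2F(x)v$, and the two differ by at most $|g||v|$.*

*(c) If $\|\nabla^2F\|\le1$ on $\Omega$, then $F(x^+)\ge F(x)+|g|^2/2$.*

*Proof.* In the Euclidean case, (a) and (b) are trivial. On the sphere $g\perp x$. Hence the angle between $x$ and $x^+$ is $\arctan|g|$, and $|x^+-x-g|=\sqrt{1+|g|^2}-1$. This gives (a).

Since $F$ is homogeneous of degree zero, $\langle x,\nabla F(x)\rangle=0$ and $\nabla^2F(x)x=-g$. This gives (b).

In both cases $F(x^+)=F(x+g)$, and the segment from $x$ to $x+g$ lies in $\Omega$. So (c) follows from Taylor's formula. ∎

**Lemma 2.** *Let $y_0$ be $\gamma$-certified for $F$, and let $\mathcal B$ be the closed ball of radius $\gamma/6$ around $y_0$. Suppose that the second and third derivatives of $F$ have norm at most $1$ on $\Omega\cap\mathcal B$. Then the iterates $y_{t+1}=\Pi(y_t+\nabla F(y_t))$ converge to a critical point $x_\star$, with*
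$$\mathrm{Hess}\,F(x_\star)\preceq-\frac\gamma2I,\qquad |y_t-x_\star|\le\frac\gamma6\,e^{-\gamma t/4}.$$

*Proof.* Let $y\in\mathcal X\cap\mathcal B$, and let $v'$ be a unit tangent vector at $y$. There is a unit tangent vector $v$ at $y_0$ with $|v-v'|\le|y-y_0|$. On the sphere, it is obtained by rotating in the plane of $y$ and $y_0$. Therefore
$$\langle v',\nabla^2F(y)v'\rangle\le-\gamma+3|y-y_0|\le-\gamma/2 ,$$
and $-I\preceq\mathrm{Hess}\,F\preceq-(\gamma/2)I$ on $\mathcal X\cap\mathcal B$.

Put $g_t=\nabla F(y_t)$. We claim that $|g_t|\le(1-\gamma/4)^t\gamma^2/24$. If this holds up to time $t$, then $y_0,\dots,y_{t+1}\in\mathcal B$ by Lemma 1(a), since the geometric series sums to $\gamma/6$. Taylor's formula and Lemma 1(a),(b) then give
$$|g_{t+1}|\le\big|(I+\mathrm{Hess}\,F(y_t))g_t\big|+2|g_t|^2\le\Big(1-\frac\gamma2+\frac\gamma{12}\Big)|g_t| .$$
This proves the claim. The lemma follows by summing the step lengths. ∎

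The next lemma reverses time. The *forward walk* is $w'_j=w+\sqrt\tau\sum_{i\le j}\xi_i$.

**Lemma 3.** *If $w$ is $\sigma$-diffuse, then the laws of $(K,w_0,\dots,w_K)$ and $(K,w'_0,\dots,w'_K)$ are within total variation distance $\sqrt{DJ\tau}/\sigma$.*

*Proof.* Condition on $K$ and $\xi_1,\dots,\xi_K$. The two paths have the same increments. They start at $w-S$ and at $w$ respectively, where $S=\sqrt\tau\sum_{i\le K}\xi_i$. The distance is thus at most $\mathbb E|S|/\sigma\le\sqrt{DJ\tau}/\sigma$. ∎

The last lemma says that few evaluations of the likelihood cannot detect the spike.

**Lemma 4.** *Let $u$ be uniform on $\mathbb S^{n-1}$. Consider a randomized procedure that evaluates $\langle Y,y^{\otimes k}\rangle$ at no more than $Q$ adaptively chosen points $y\in\mathbb R^n$. Let $\mathbb P_\lambda$ be the joint law of $u$, the internal randomness, and the values obtained. Then*
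$$d_{\rm TV}(\mathbb P_0,\mathbb P_\lambda)^2\le(2k-1)!!\;\lambda^2Q/n^{k-1}.$$

*Proof.* Apply Gram–Schmidt to the queried tensors $y_i^{\otimes k}$, discarding redundant queries. This produces adaptively chosen orthonormal tensors $A_1,A_2,\dots$, and the procedure equivalently observes the numbers $\sqrt{2n}\,\langle Y,A_i\rangle$. Given $u$ and the past, the $i$-th number has law $\mathsf N(\sqrt{2n}\,\lambda\langle u^{\otimes k},A_i\rangle,1)$.

Let $P$ be the orthogonal projector onto the span of the $y_i^{\otimes k}$. The chain rule gives
$$\mathrm{KL}(\mathbb P_0\,\|\,\mathbb P_\lambda)=n\lambda^2\,\mathbb E_0|Pu^{\otimes k}|^2 .$$
Under $\mathbb P_0$, the projector $P$ is independent of $u$. We conclude by Lemma 5 in the appendix and Pinsker's inequality. ∎

### 4.3 Proof of Theorem 1

Theorems 1 and 2 both rest on the following proposition about forward walks, whose proof is deferred to Section 4.6. For use in Theorem 2, we allow a small drift and an arbitrary norm $\|\cdot\|$ on $\mathbb R^D$.

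**Proposition 1.** *Assume (A2). Assume (A1), with operator norms taken with respect to the norm $|x|+\|w\|$. Let $(x_0,w_0)$, $K$ and $\xi_1,\xi_2,\dots$ be independent, with $K$ uniform on $\{0,\dots,J-1\}$ and $\xi_j\sim\mathsf N(0,I_D)$. Let*
$$w_{j+1}=w_j+d(w_j)+\sqrt\tau\,\xi_{j+1},$$
*define $x_j$ by (3), and put $g_j=\nabla_xF(x_j,w_j)$. Suppose that*
$$\sup_{w\in\mathcal W}\|d(w)\|\le1/J,\qquad J\tau\,\mathbb E\|\xi_1\|^2\le1. \tag{7}$$
*Let $\mathcal R$ be the event that $w_j\in\mathcal W$ for all $j\le2J$. Then the following hold.*

*(a) Energy budget. We have $\mathbb E\big[\mathbf 1_{\mathcal R}\sum_{j<2J}|g_j|^2\big]\le20$.*

*(b) Curvature at a typical time. Let $\delta\in(0,1)$, and let $\ell\ge2$ be an integer with*
$$\ell\ge\frac{20}{\delta^3\alpha^2J\tau},\qquad J\ge\frac{12000\,\ell^4}{\delta}. \tag{8}$$
*Then, with probability at least $1-8\delta-\mathbb P(\mathcal R^c)$, the event $\mathcal R$ holds and $x_K$ is $(1/\ell)$-certified for $F(\cdot,w_K)$.*

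*Proof of Theorem 1.* Apply the proposition to the forward walk $w'_j$, with $d=0$ and the Euclidean norm. Since $J\tau=\delta^2\sigma^2/D$, conditions (7) and (8) hold.

By Doob's inequality,
$$\mathbb P\Big(\max_{j\le2J}|w'_j-w|>\sigma\Big)\le\frac{2J\tau D}{\sigma^2}=2\delta^2\le\delta .$$
Hence $\mathbb P(\mathcal R^c)\le2\delta$. With probability at least $1-10\delta$, the $K$-th point of the walk therefore lies in $\mathcal W$, and $x_K$ is $(1/\ell)$-certified for it.

This event depends only on $K$ and on the walk up to time $K$. By Lemma 3, it has probability at least $1-11\delta$ for the backward walk. For that walk, $w_j=w$ for all $j\ge K$. Since $K<J$, Lemma 2 finishes the proof. ∎

*Proof of Corollary 1.* Take $w=G/\sqrt{2n}$, which is $n^{-1/2}$-diffuse in dimension $D=n^k$. Let $\mathcal W=\{\|w\|_{\rm inj}\le c_k+1\}$ and
$$F(x,w)=h\,\big[\lambda\langle u,x\rangle^k+\langle w,x^{\otimes k}\rangle\big].$$
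Assumption (A1) holds with $h=c/(1+\lambda)$, for a small constant $c=c(k)$. For a unit vector $v\perp x$,
$$\nabla_w\langle v,\nabla_xF\rangle=h\sum_{i=1}^k x^{\otimes(i-1)}\otimes v\otimes x^{\otimes(k-i)}. \tag{9}$$
This tensor has norm $h\sqrt k$, so (A2) holds with $\alpha=h$.

By (6), the unit ball around $w$ lies in $\mathcal W$ with probability at least $1-e^{-n}$. If $\delta<e^{-n}$, we enlarge the radius of $\mathcal W$ and shrink $h$ by a factor $O(\log(1/\delta))$. By Gaussian concentration, this reduces the exceptional probability to $\delta$.

The algorithm needs only $Y$, because $F(x,w-a)=h\langle Y-a,x^{\otimes k}\rangle$. It need not test whether $w_j\in\mathcal W$, since in the proof of Theorem 1 this holds for all $j\le K$ on the event of success. ∎

### 4.4 Proof of Theorem 2

The algorithm is rotation invariant, so we may take $u$ uniform on the sphere. We first analyze the case $\lambda=0$, and then transfer the conclusion.

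**Step 1. Pure noise.** Let $\|w\|=\|w\|_{\rm inj}/c_k$, let $\mathcal W=\{\|w\|\le1\}$, and let $F(x,w)=h\langle w,x^{\otimes k}\rangle$. Choose $h=h(k)\le1$ so that (A1) holds with $1/2$ in place of $1$. By (9), assumption (A2) holds with $\alpha=h$.

For $\lambda=0$, the recursion (4) is a stationary Gaussian autoregression, and hence it is reversible. So $(K,Y_0,\dots,Y_K)$ has exactly the law of $(K,w_0,\dots,w_K)$ in Proposition 1, with
$$w_0\sim\mathsf N\Big(0,\frac{I}{2n}\Big),\qquad d(w)=-\frac wJ,\qquad \tau=\frac{1-\rho^2}{2n}.$$
We have $1/(2n)\le J\tau\le1/n$, and $\mathbb E\|\xi_1\|^2\le n$ by (6). Thus (7) holds. Condition (8) holds with $\ell=\lceil40n/(\delta^3h^2)\rceil$ and $J=\lceil Cn^4\rceil$, for $C$ large. By stationarity and (6), $\mathbb P(\mathcal R^c)\le(2J+1)e^{-n}=o(1)$. On $\mathcal R$, the iterations (3) and (5) coincide up to time $K$.

Define the event
$$\mathcal E=\big\{x_K\text{ is }(1/\ell)\text{-certified for }hf\big\}\cap\big\{\langle u,x_K\rangle^2\le1/(\delta n)\big\}.$$
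When $\lambda=0$, the point $x_K$ is independent of $u$. Proposition 1(b) and Markov's inequality give $\mathbb P_0(\mathcal E)\ge1-9\delta-o(1)$.

**Step 2. Change of measure.** Each $Y_j$ is a known multiple of $Y$ plus noise generated by the algorithm. Each step of (5) therefore needs one gradient of the polynomial $y\mapsto\langle Y,y^{\otimes k}\rangle$. Deciding whether $x_K$ is certified needs one more gradient and one Hessian.

By polynomial interpolation, every entry of a gradient or Hessian is determined by at most $(k+1)^2$ values of the polynomial. So $\mathcal E$ is determined by $u$ and by a procedure making $Q=O(nJ+n^2)=O(n^5)$ evaluations. Lemma 4 gives
$$|\mathbb P_\lambda(\mathcal E)-\mathbb P_0(\mathcal E)|^2=O\big(\lambda^2n^{6-k}\big)=o(1).$$

**Step 3. Convergence.** Suppose that $\mathcal E$ holds and that $G/\sqrt{2n}\in\mathcal W$. Under $\mathbb P_\lambda$, this has probability at least $1-9\delta-o(1)$. The noise part of $hf$ then has second and third derivatives bounded by $1/2$.

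On the ball of radius $1/\ell$ around $x_K$, we have $|\langle u,\Pi(x)\rangle|=O(n^{-1/2})$. On that ball, the second and third derivatives of the signal part $\lambda\langle u,\Pi(x)\rangle^k$ are therefore $O(\lambda n^{-(k-3)/2})=o(1)$.

Lemma 2 thus applies to $hf$ with $\gamma=1/\ell$. Its limit point satisfies $|\langle u,x_\star\rangle|\le(\delta n)^{-1/2}+1/\ell$. Since $\ell=\Theta(n)$, the theorem follows for $C$ large enough. ∎

### 4.5 Proof of Theorem 3

By Lemma 3, it suffices to run the algorithm along the forward walk $w'_j$, and to show that $s_K$ fails to be a local optimum for $w'_K$ with probability at most $\delta$.

Let $p_j$ be the probability that the algorithm moves at time $j$, and let $V_j=\langle w'_j,\phi(s_j)\rangle$. Then
$$V_{j+1}-V_j=\langle w'_j,\phi(s_{j+1})-\phi(s_j)\rangle+\sqrt\tau\,\langle\xi_{j+1},\phi(s_{j+1})\rangle .$$
The first term exceeds $\sqrt\tau$ if there is a move, and it vanishes otherwise. The second term has mean zero, because $s_{j+1}$ is independent of $\xi_{j+1}$. Summing over $j$,
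$$\sqrt\tau\sum_{j=0}^Jp_j\le\mathbb E[V_{J+1}-V_0]\le R\Big(2\,\mathbb E|w|+\sqrt{(J+1)\tau D}\Big)\le2R\,(\mathbb E|w|+\sigma). \tag{10}$$

Suppose that $s_j$ is not a local optimum for $w'_j$, but that no move is made at time $j$. Then $s_{j+1}=s_j$ has a neighbor $s$ whose gain under $w'_j$ is positive. In particular $\phi(s)\ne\phi(s_j)$, so $|\phi(s)-\phi(s_j)|\ge1$.

The next step of the walk adds to this gain an independent centered Gaussian of variance at least $\tau$. A move is therefore made at time $j+1$ with conditional probability at least $\mathbb P(\mathsf N(0,1)>1)>1/7$. It follows that
$$\mathbb P\big(s_j\text{ is not a local optimum for }w'_j\big)\le p_j+7p_{j+1}.$$
Average over $j<J$ and use (10). The failure probability is at most
$$\frac{16R\,(\mathbb E|w|+\sigma)}{J\sqrt\tau}=\frac{16R\sqrt D}{\delta\sqrt J}\Big(1+\frac{\mathbb E|w|}\sigma\Big)\le\delta .\qquad∎$$

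### 4.6 Proof of Proposition 1

Write $\eta_j=w_{j+1}-w_j$. By (7), for $j<2J$,
$$\mathbb E\big[\mathbf 1_{\mathcal R}\|\eta_j\|^2\big]\le\frac2{J^2}+\frac2J\le\frac4J . \tag{11}$$

#### 4.6.1 Part (a): Energy budget

On $\mathcal R$, apply Lemma 1(c) in the variable $x$, and then Taylor's formula in the variable $w$. For $j<2J$ this gives
$$F(x_{j+1},w_{j+1})\ge F(x_j,w_j)+\tfrac12|g_j|^2+\langle\nabla_wF(x_{j+1},w_j),\eta_j\rangle-\tfrac12\|\eta_j\|^2 .$$
The drift contributes at most $1/J$ in absolute value to the inner product. The noise contributes, in total,
$$M=\sqrt\tau\sum_{j<2J}\mathbf 1\{w_j\in\mathcal W\}\,\langle\nabla_wF(x_{j+1},w_j),\xi_{j+1}\rangle .$$
The pair $(x_{j+1},w_j)$ is determined before $\xi_{j+1}$ is drawn. So $M$ is a sum of martingale differences, and $\mathbb EM^2\le2J\tau\,\mathbb E\|\xi_1\|^2\le2$.

Summing over $j$ and using $|F|\le1$, we obtain on $\mathcal R$
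$$\tfrac12\sum_{j<2J}|g_j|^2\le2+2+|M|+\tfrac12\sum_{j<2J}\|\eta_j\|^2 .$$
By (11), $\mathbb E\big[\mathbf 1_{\mathcal R}\sum_{j<2J}|g_j|^2\big]\le2(4+\sqrt2+4)\le20$. ∎

#### 4.6.2 Part (b): Curvature at a typical time

Define $b>0$ by $b^2=20/(\delta J)$. Condition (8) implies
$$b\le\frac1{24\,\ell^2},\qquad \frac b{\sqrt\ell}\le\delta\alpha\sqrt\tau . \tag{12}$$

**Step 1. A quiet window.** For each $0\le i\le\ell$, the index $K+i$ is uniform on $J$ values smaller than $2J$, and it is independent of the process. By part (a) and (11),
$$\mathbb E\big[\mathbf 1_{\mathcal R}|g_{K+i}|^2\big]\le\delta b^2,\qquad \mathbb E\big[\mathbf 1_{\mathcal R}\|\eta_{K+i}\|^2\big]\le\delta b^2 .$$
Let $\mathcal Q$ be the event that $\mathcal R$ holds and
$$|g_K|\le b,\qquad |g_{K+\ell}|\le b,\qquad \sum_{i<\ell}|g_{K+i}|^2\le\ell b^2,\qquad \sum_{i<\ell}\|\eta_{K+i}\|^2\le\ell b^2 .$$
Markov's inequality gives $\mathbb P(\mathcal R\setminus\mathcal Q)\le4\delta$. On $\mathcal Q$, the gradient at time $K$ is small enough for certification, by (12).

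Let $\mu$ be the largest eigenvalue of $\mathrm{Hess}\,F(x_K,w_K)$, and let $v$ be a corresponding unit tangent eigenvector. It remains to prove that
$$\mathbb P\big(\mathcal Q\cap\{\mu>-1/\ell\}\big)\le4\delta. \tag{13}$$

**Step 2. Linearization.** Put $z_j=(x_j,w_j)$, and define
$$\Gamma(z)=\langle v,\nabla_xF(z)\rangle,\qquad a_i=\Gamma(z_{K+i}),\qquad \zeta_i=\langle\nabla_w\Gamma(z_K),\xi_{K+i+1}\rangle .$$
Let $\mathcal F$ be the $\sigma$-field generated by $K$ and the process up to time $K$. Conditionally on $\mathcal F$, and provided $w_K\in\mathcal W$, the $\zeta_i$ are i.i.d. centered Gaussians. By (A2), their variance is at least $\alpha^2$.

Define $e_i$ by
$$a_{i+1}=(1+\mu)\,a_i+\sqrt\tau\,\zeta_i+e_i,\qquad 0\le i<\ell . \tag{14}$$
We claim that, on $\mathcal Q$,
$$\Big(\sum_{i<\ell}e_i^2\Big)^{1/2}\le7\,\ell^{3/2}b^2\le\frac b{\sqrt\ell}. \tag{15}$$

Let $\Delta_i=|g_{K+i}|+\|\eta_{K+i}\|$. By Lemma 1(a), this bounds the length of $z_{K+i+1}-z_{K+i}$. On $\mathcal Q$ we have $\sum_{i<\ell}\Delta_i^2\le4\ell b^2$, and hence $\sum_{i<\ell}\Delta_i\le2\ell b$. The points $z_K,\dots,z_{K+\ell}$ and the segments joining them therefore lie in $\Omega\times\mathcal W$, within distance $2\ell b$ of $z_K$.

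By (A1), the second derivative of $\Gamma$ has norm at most $1$. Writing $j=K+i$, we get
$$\Big|a_{i+1}-a_i-\langle\nabla_x^2F(z_K)v,\;x_{j+1}-x_j\rangle-\langle\nabla_w\Gamma(z_K),\eta_j\rangle\Big|\le2\ell b\,\Delta_i .$$
By Lemma 1(a),(b), the first inner product differs from $\mu a_i=\mu\langle v,g_j\rangle$ by at most
$$|g_K||g_j|+\tfrac12|g_j|^2\le\big(b+\tfrac12\sqrt\ell\,b\big)|g_j|\le\ell b\,\Delta_i .$$
The second inner product differs from $\sqrt\tau\,\zeta_i$ by at most $\|d(w_j)\|\le1/J\le b^2$.

Hence $|e_i|\le3\ell b\,\Delta_i+b^2$. This gives the first inequality in (15), and the second follows from (12).

**Step 3. Anti-concentration.** On the event $\{w_K\in\mathcal W,\ \mu>-1/\ell\}$, which belongs to $\mathcal F$, put
$$r=\frac1{1+\mu},\qquad S=\Big(\sum_{i=1}^\ell r^{2i}\Big)^{1/2}.$$
For $1\le i\le\ell$ we have $r^{\ell-i}\le(1-1/\ell)^{-\ell}\le4$. Consequently $r^\ell\le4S/\sqrt\ell$.

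Solving the recursion (14) gives
$$Z:=a_0+\sqrt\tau\sum_{i<\ell}r^{i+1}\zeta_i=r^\ell a_\ell-\sum_{i<\ell}r^{i+1}e_i .$$
On $\mathcal Q$ we have $|a_\ell|\le b$. By Cauchy–Schwarz, (15) and (12),
$$|Z|\le\frac{4Sb}{\sqrt\ell}+\frac{Sb}{\sqrt\ell}\le5\,\delta\,\alpha\sqrt\tau\,S .$$

On the other hand, $a_0$, $r$ and $S$ are $\mathcal F$-measurable. Conditionally on $\mathcal F$, the variable $Z$ is therefore Gaussian, with standard deviation at least $\alpha\sqrt\tau\,S$. Whatever its mean, it satisfies the last inequality with conditional probability at most $10\delta/\sqrt{2\pi}\le4\delta$. This proves (13), and with it the proposition. ∎

## Appendix A. A technical lemma

**Lemma 5.** *Let $P$ be the orthogonal projector onto the span of $y_1^{\otimes k},\dots,y_Q^{\otimes k}$, and let $u$ be uniform on $\mathbb S^{n-1}$. Then*
$$\mathbb E|Pu^{\otimes k}|^2\le(2k-1)!!\;Q/n^k .$$

*Proof.* Let $g\sim\mathsf N(0,I_n)$. Since $\mathbb E|g|^{2k}\ge n^k$, it suffices to show that $\mathbb E\langle g^{\otimes k},Pg^{\otimes k}\rangle\le(2k-1)!!\,Q$.

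By Wick's formula, this expectation is a sum over the $(2k-1)!!$ pairings of the $2k$ indices of $P$. The range of $P$ consists of symmetric tensors. A pairing with $m$ pairs inside each side therefore contributes
$$\mathrm{tr}(TPT^{\mathsf T})=\|PT^{\mathsf T}\|_F^2 ,$$
where $T:(\mathbb R^n)^{\otimes k}\to(\mathbb R^n)^{\otimes(k-2m)}$ is the partial trace $(TA)_c=\sum_{a\in[n]^m}A_{a,a,c}$. We show that each such term is at most $Q$.

The range of $N=PT^{\mathsf T}$ lies in the span of the $y_i^{\otimes k}$. So there are tensors $t_i\in(\mathbb R^n)^{\otimes(k-2m)}$ such that
$$N_{(a,a',c),\,c'}=\sum_{i\le Q}(y_i^{\otimes m})_a\,(y_i^{\otimes(k-2m)})_c\;(y_i^{\otimes m})_{a'}\,(t_i)_{c'} .$$
Rearrange these entries into a square matrix $\widetilde N$, with rows indexed by $(a,c)$ and columns by $(a',c')$. The last display shows that $\widetilde N$ has rank at most $Q$. It has the same Frobenius norm as $N$, and $\mathrm{tr}\,\widetilde N=\mathrm{tr}(TN)=\|N\|_F^2$. Hence
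$$\|N\|_F^2=\mathrm{tr}\,\widetilde N\le\sqrt Q\,\|\widetilde N\|_F=\sqrt Q\,\|N\|_F ,$$
so that $\|N\|_F^2\le Q$. ∎
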